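\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sd}{sd}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\tO}{\widetilde O}

\title{\bf On the universality of the Pearcey and spiked Airy kernels for random Hermitian matrices with external source}
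\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Gaussian unitary ensemble with external source, the closing of a gap is described by the Pearcey kernel, and the separation of outliers by the Baik--Ben Arous--P\'ech\'e kernel. We obtain both limits for polynomial potentials and sources of arbitrary rank, under a mild condition on the limiting spectrum of the source. For every such potential, an interior zero of the density of order at most one is a cubic cusp, and its double scaling limit is the Pearcey process. For convex potentials, square-root edges and cubic cusps are the only zeros of the density in its support.
\end{abstract}

\section{Introduction}

Let $V$ be a real polynomial of even degree $d\ge2$ with positive leading coefficient, and let $A=\diag(a_1,\dots,a_n)$ be real. The matrix model with external source is the probability density
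\begin{equation}\label{eq:model}
 p(M)=c_n e^{-n\Tr(V(M)-AM)}
\end{equation}
on $n\times n$ Hermitian matrices. By the Harish-Chandra--Itzykson--Zuber formula, the eigenvalues $\lambda_1<\dots<\lambda_n$ have density proportional to
\begin{equation}\label{eq:jpdf}
 \det(\phi_i(\lambda_j))_{1\le i,j\le n}\prod_{i<j}(\lambda_j-\lambda_i)\prod_{j=1}^n e^{-nV(\lambda_j)},
\end{equation}
where the $\phi_i$ form a basis of the solutions of $\prod_i(\frac{d}{dx}-na_i)\phi=0$. This is a determinantal process \cite{ZJ}. Its kernel is given by a Riemann--Hilbert problem whose size exceeds the number of distinct $a_i$ by one \cite{BK,DK}.

The source produces two critical phenomena, both well understood when $V$ is quadratic. A few eigenvalues of $A$ can pull eigenvalues of $M$ out of the support, and the transition is governed by a deformation of the Airy kernel \cite{BBP,Peche}. A source of large rank can open a gap, and this transition is governed by the Pearcey kernel \cite{BH,TW,BK3,CP}. The second result extends to matrices with independent entries \cite{EKS}.

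Less is known for other potentials. Baik \cite{Baik} expressed the kernel through ordinary orthogonal polynomials in order to study sources of fixed rank, and observed that this expression does not seem suitable when the rank grows. For fixed rank, Baik and Wang \cite{BW1,BW2} proved that the first transition is universal for regular $V$ that are convex beyond the edge. Slowly growing rank was treated in \cite{BBLP}. For large rank, the Riemann--Hilbert analysis has been carried out in the regular cases for even $V$ and two eigenvalues $\pm a$ of equal multiplicity \cite{BDK}, and for equispaced sources \cite{CW}. Mart\'inez-Finkelshtein and Silva \cite{MS} classified the singularities of the density for two distinct eigenvalues, under a boundedness hypothesis. Wang and Xu \cite{WX} found the critical kernels for the even quartic potential with source $\pm a$. In this paper we establish both transitions without any restriction on the degree of $V$, on the number of distinct $a_i$, or on symmetry.

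We first describe the setting. The potential in \eqref{eq:model} may be a sequence $V_n$ of polynomials of degree $d$ whose coefficients converge to those of $V$. The $a_i$ depend on $n$ and lie in a fixed interval $[-L,L]$. For a fixed $k\ge0$ we assume that
\begin{equation}\label{eq:A}
 \alpha_n=\frac1n\sum_{i=1}^n\delta_{a_i}\to\alpha,\qquad \max_{i>k}\dist(a_i,\supp\alpha)\to0 ,
\end{equation}
and we call $a_1,\dots,a_k$ the spikes. We also assume that
\begin{equation}\label{eq:thick}
 \int\frac{d\alpha(a)}{(z-a)^2}=\infty\qquad\text{for all } z\in\supp\alpha .
\end{equation}
This holds for every measure with finite support. It also holds for piecewise continuous densities on finitely many intervals which vanish at most linearly.

The empirical measure of $M$ converges to a measure $\mu$ which depends only on $(V,\alpha)$. Set
\[
 G(x)=\int\frac{d\mu(\lambda)}{x-\lambda},\qquad Z(x)=V'(x)-G(x).
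\]
Define the matrix polynomial $\bD(x)=(V_n'(x)-V_n'(M))(x-M)^{-1}$, let $D_i(x)=\Ex\,\bD(x)_{ii}$, and set
\begin{equation}\label{eq:Fn}
 F_n(x,z)=V_n'(x)-z-\frac1n\sum_{i>k}\frac{D_i(x)}{z-a_i}.
\end{equation}
The set $F_n=0$ is the spectral curve of the model (compare \cite{EO,MS}). The functions $F_n$ converge locally uniformly on $\C\times(\C\setminus\supp\alpha)$ to a function $F$ which depends only on $(V,\alpha)$, and $F(x,Z(x))=0$. These facts are verified in Section~\ref{sec:one}.

We call $E\in\supp\mu$ a \emph{zero} of $\mu$ if $\mu([E-h,E+h])=o(h)$ as $h\downarrow0$. A zero is \emph{steep} if $\int(\lambda-E)^{-2}d\mu(\lambda)=\infty$. For example, a density comparable to $|\lambda-E|^{\nu}$ with $0<\nu\le1$ has a steep zero. We consider three cases:
\begin{itemize}
\item[(a)] $V$ is arbitrary, and $E$ is a steep zero in the interior of $\supp\mu$;
\item[(b)] $E=\max\supp\mu$ is a steep zero, and $V$ is convex on $[E,\infty)$;
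\item[(c)] $V$ is convex, and $E$ is any zero.
\end{itemize}

\begin{thm}\label{thm:shape}
In each of these cases, $Z(x)$ tends to a point $z_0\in\R\setminus\supp\alpha$ as $x\to E$ in the upper half-plane, and $F(E,z_0)=0<\partial_xF(E,z_0)$. There is $\gamma>0$ such that the solution $x=X(z)$ of $F=0$ near $(E,z_0)$ and the density $\rho$ of $\mu$ behave in one of two ways.
\begin{itemize}
\item Edge: $X(z)-E\sim\pm\gamma(z-z_0)^2$. Then $\rho(x)\sim\frac1\pi|(x-E)/\gamma|^{1/2}$ on one side of $E$, and $\rho=0$ on the other side.
\item Cusp: $X(z)-E\sim-\gamma(z-z_0)^3$. Then $\rho(x)\sim\frac{\sqrt3}{2\pi}|(x-E)/\gamma|^{1/3}$.
\end{itemize}
If $V$ is convex, then $\rho$ is continuous, and it is positive on $\supp\mu$ except at finitely many edges and cusps.
\end{thm}

Thus $E$ is always a cusp in case (a). At an edge we may assume that the sign is $+$, after replacing $M$ by $-M$ if necessary. Put $q=2$ at an edge and $q=3$ at a cusp. For large $n$, let $x=X_n(z)$ solve $F_n=0$ near $(E,z_0)$. Let $z_n$ be the zero of the derivative $X_n^{(q-1)}$ near $z_0$, which is real and tends to $z_0$. Set
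\begin{equation}\label{eq:param}
 E_n=X_n(z_n),\qquad N=(\gamma n)^{1/(q+1)},\qquad \tau_n=nN^{-2}X_n'(z_n).
\end{equation}
For real $b_1,\dots,b_k$, define the kernel
\begin{equation}\label{eq:K}
 \K(\xi,\xi')=\frac1{(2\pi i)^2}\int du\int dv\,
 \frac{e^{\Phi(u)-\xi u}}{e^{\Phi(v)-\xi'v}}\,\frac1{u-v}\prod_{j=1}^k\frac{u-b_j}{v-b_j}.
\end{equation}
The phase and the contours, which consist of rays, are as follows. Fix $r>\max(0,b_1,\dots,b_k)$.
\begin{itemize}
\item At an edge, $\Phi(u)=u^3/3$. The $u$-contour runs from $\infty e^{-\pi i/3}$ through $r+1$ to $\infty e^{\pi i/3}$. The $v$-contour runs from $\infty e^{-2\pi i/3}$ through $r$ to $\infty e^{2\pi i/3}$.
\item At a cusp, $\Phi(u)=-u^4/4+\tau u^2/2$. The $u$-contour is $r+1+i\R$, oriented upward. The $v$-contour runs from $\infty e^{-3\pi i/4}$ through $r$ to $\infty e^{3\pi i/4}$, and from $\infty e^{\pi i/4}$ through $r+2$ to $\infty e^{-\pi i/4}$.
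\end{itemize}
For $k=0$ these are the Airy and Pearcey kernels. For $k\ge1$ they are the kernel of \cite{BBP} and the Pearcey kernel with inliers \cite{ADMV}.

\bigskip

The main result is the following.

\begin{thm}\label{thm:main}
Let $E$ be as in {\rm(a)}, {\rm(b)} or {\rm(c)}. Suppose that $N(a_i-z_n)\to b_i\in\R$ for $i\le k$. At a cusp, suppose also that $\tau_n\to\tau\in\R$. Then the point process
\[
 \Big\{\frac nN(\lambda_j-E_n)\Big\}_{j=1}^n
\]
converges in distribution to the determinantal process with kernel \eqref{eq:K}. In case {\rm(b)}, moreover,
\begin{equation}\label{eq:top}
 \Prob\Big(\frac nN(\lambda_{\max}-E_n)\le\xi\Big)\to\det(1-\K|_{(\xi,\infty)}),\qquad \xi\in\R.
\end{equation}
\end{thm}

The parameters \eqref{eq:param} involve expectations at finite $n$. Under a convexity condition they can be computed from a limiting curve. Let $W_1$ denote the Wasserstein distance.

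\begin{thm}\label{thm:rate}
Let $E$ be as in {\rm(a)}, {\rm(b)} or {\rm(c)}, and suppose that
\begin{equation}\label{eq:C}
 V(x)-\int\log|x-\lambda|\,d\mu(\lambda)-cx^2\quad\text{is convex for some } c>0.
\end{equation}
This holds whenever $V''>0$. Let $\tilde\alpha_n$ be probability measures, supported within distance $o(1)$ of $\supp\alpha$, with $W_1(\alpha_n,\tilde\alpha_n)=O(n^{-1})$. Let $x=\tilde X_n(z)$ be the limiting curve of the pair $(V_n,\tilde\alpha_n)$ near $(E,z_0)$. Then $X_n-\tilde X_n=O(n^{-1})$ in a complex neighborhood of $z_0$.

In particular, if $V_n=V$ and $W_1(\alpha_n,\alpha)=O(n^{-1})$, then $\tau_n\to0$, and Theorem~\ref{thm:main} holds with $E$ and $z_0$ in place of $E_n$ and $z_n$.
\end{thm}

\medskip

For example, let $V''>0$, let $\alpha$ satisfy \eqref{eq:thick}, and let the $a_i$ be the quantiles of $\alpha$. Then the eigenvalues converge to the Airy process at every endpoint of the support, and to the Pearcey process at every interior zero of the density. No further assumption is needed.

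When \eqref{eq:C} fails, we do not estimate the rate at which $X_n\to X$, so the critical window is located by the finite-$n$ curve. Every value of $\tau$ is nevertheless attained when a gap closes. Indeed, let $V^s$ be a continuous family of potentials for which $\mu$ has a cusp at $E$ when $s=0$, a gap near $E$ when $s>0$, and a positive density near $E$ when $s<0$. The number $X_n'(z_n)$ is the maximum of $X_n'$ near $z_0$. It is continuous in $s$, and its limit has the sign of $s$. Hence $\tau_n=\tau$ for $V_n=V^{s_n}$ with suitable $s_n\to0$.

The hypotheses cannot simply be removed. Interior zeros that are not steep, such as those of order $2$ and $5/3$, lead to other kernels \cite{BI,WX}. Without the convexity in (b), a spike can create an outlier before it reaches $z_0$ \cite{BW1}. Without \eqref{eq:thick}, other behavior occurs even for quadratic $V$ \cite{CNV}.

The proofs use no Riemann--Hilbert problem. We first show that linear statistics have bounded fluctuations for every $V$ and $A$ (see \cite{DFK} for fluctuation results under assumptions on recurrence coefficients). The argument is a monotone coupling of Gibbs samplers in the spirit of \cite{CH}, with the labels shifted by one. Positivity of the spectral measure of a spike then shows that the spectral curve is smooth at $(E,z_0)$. Next we write $M$ as a matrix $Y$ plus an independent Gaussian matrix, using a form of the reverse heat flow of \cite{EPRSY}. We show that $Y$ has a gap containing exactly $k$ eigenvalues; the exclusion of further eigenvalues follows an idea of \cite{HT}. Steepest descent along Biane's curve \cite{Biane}, as in \cite{CP}, finishes the proof.

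\section{Proof of Theorem~\ref{thm:shape}}\label{sec:one}

We write $\tr=n^{-1}\Tr$, $\sd$ for the standard deviation, and $O_2$ for a bound in $L^2(\Prob)$. The positive constants $c,C$ may change from line to line, and $n$ is large.

\begin{lem}\label{lem:conc}
For every sufficiently large $R$ we have $\Prob(\|M\|>s)\le e^{-ns}$ for $s\ge R$. Under the law conditioned on $\|M\|\le R$, every real $1$-Lipschitz function $f$ satisfies
\begin{equation}\label{eq:conc}
 \Prob\big(|\Tr f(M)-\Ex\Tr f(M)|>2R+s\big)\le2e^{-s^2/(2R^2)},\qquad s>0.
\end{equation}
\end{lem}

\begin{proof}
The density \eqref{eq:jpdf} is proportional to $I(\lambda)\prod_{i<j}(\lambda_j-\lambda_i)^2\prod_je^{-nV_n(\lambda_j)}$, where
\[
 I(\lambda)=\int_{U(n)}e^{n\Tr AU\diag(\lambda)U^*}dU,\qquad |\partial_j\log I|\le nL.
\]
Compare an eigenvalue at $x$ with one that is uniform on $[-1,1]$, using Jensen's inequality. This bounds the one-point density by
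\[
 e^{n(C+L|x|-V_n(x))}(1+x^2)^n\,\Ex\prod_j(1+\lambda_j^2).
\]
The expectation is at most $e^{Cn}$, because $\Ex\prod_j(1+\lambda_j^2)^n$ is a ratio of two partition functions of size $e^{O(n^2)}$. The first claim follows.

Now let $\lambda$ and $\tilde\lambda$ have densities of the form \eqref{eq:jpdf} on $[-R,R]$, with positive continuous weights $w$ and $\tilde w$ in place of $e^{-nV}$. Suppose that $\log(\tilde w/w)$ is $2/R$-Lipschitz. We claim that they can be coupled so that
\begin{equation}\label{eq:order}
 \lambda_j\le\tilde\lambda_{j+1},\qquad 1\le j<n.
\end{equation}
Set $\lambda_0=-R$ and $\tilde\lambda_{n+1}=R$, and keep these two fixed. Repeatedly choose $j\in\{0,\dots,n\}$ at random, and resample $\lambda_j$ and $\tilde\lambda_{j+1}$ from their conditional laws using the same quantile. Each of the two Gibbs samplers converges to its stationary law. It therefore suffices to show that a step with $1\le j<n$ preserves \eqref{eq:order}.

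The two conditional laws live on $(\lambda_{j-1},\lambda_{j+1})$ and $(\tilde\lambda_j,\tilde\lambda_{j+2})$, whose endpoints are ordered. They are stochastically ordered if the ratio of their densities is nondecreasing on the intersection $J$ of these intervals. Up to a constant, this ratio is
\begin{equation}\label{eq:ratio}
 \frac{\tilde w(x)}{w(x)}\,\bigg|\frac{\tilde P(x)}{P(x)}\bigg|\,\bigg|\frac{\tilde\phi(x)}{\phi(x)}\bigg|.
\end{equation}
Here the polynomial $P$ and the function $\phi\in\operatorname{span}(\phi_i)$ have the zeros $\lambda_i$, $i\ne j$, while $\tilde P$ and $\tilde\phi$ have the zeros $\tilde\lambda_i$, $i\ne j+1$. Pass from the first set of zeros to the second one at a time: replace $\lambda_i$ by $\tilde\lambda_{i+1}$ for $i\ne j,n$, and replace $\lambda_n$ by $\tilde\lambda_1$. In each nontrivial replacement $s\to\tilde s$, the triple $(s,\tilde s,x)$ is in increasing cyclic order for $x\in J$.

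A replacement adds $\frac1{x-\tilde s}-\frac1{x-s}\ge0$ to the logarithmic derivative of the polynomial. The replacement $\lambda_n\to\tilde\lambda_1$ adds at least $\frac1{x+R}+\frac1{R-x}\ge2/R$. So the product of the first two factors in \eqref{eq:ratio} is nondecreasing.

A nonzero element of $\operatorname{span}(\phi_i)$ has at most $n-1$ real zeros, counted with multiplicity. The functions before and after a replacement share $n-2$ zeros, so any nontrivial combination of them has at most one more. Their ratio is therefore a continuous injection $\R\to\R\cup\{\infty\}$, which sends $s$ to $\infty$ and $\tilde s$ to $0$. After a change of sign it preserves cyclic order, and it is then positive and increasing on $J$. So the third factor in \eqref{eq:ratio} is nondecreasing too, and \eqref{eq:order} is proved.

By \eqref{eq:order} and symmetry, the mean counting functions of $\lambda$ and $\tilde\lambda$ differ by at most one. Hence the two means of $\Tr f$ differ by at most $2R$. Apply this repeatedly to the weights $e^{-nV_n+\theta f}$. We find that $\Lambda(\theta)=\log\Ex e^{\theta\Tr f(M)}$ satisfies $|\Lambda'(\theta)-\Lambda'(0)|\le2R+R^2|\theta|$. Chernoff's bound gives \eqref{eq:conc}.
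\end{proof}

By \cite{GZ}, $n^{-2}\log I(\lambda)$ converges whenever $A$ and $\lambda$ are bounded and their empirical measures converge, and the limit depends only on the two limiting measures. Combined with the large deviation principle for log-gases \cite{BG}, this gives a large deviation principle at speed $n^2$ for the empirical measure of $M$ conditioned on $\|M\|\le R$. By \eqref{eq:conc}, its rate function has only one zero. This is the measure $\mu$.

We next derive the loop equations. Let $\Xi$ be a smooth complex matrix-valued function of $M$, and set
\[
 \cJ=\Tr\Xi\,(V_n'(M)-A)-n^{-1}\operatorname{div}\Xi .
\]
A term $B_1\,dM\,B_2$ in $d\Xi$ contributes $\Tr B_1\Tr B_2$ to the divergence. Integration by parts gives $\Ex[\psi\cJ]=n^{-1}\Ex[\partial_\Xi\psi]$ for functions of polynomial growth. With $\psi=1$ and $\psi=\bar\cJ$ we obtain
\begin{equation}\label{eq:ibp}
 \Ex\cJ=0,\qquad \Ex|\cJ|^2\le n^{-1}\Ex\,\|\Xi\|_{HS}\|\nabla\cJ\|_{HS}.
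\end{equation}
Let $x$ be bounded and not real. Set $\bR=(x-M)^{-1}$, $G_n=\Ex\tr\bR$ and $Z_n=V_n'-G_n$. In the following estimates the implied constants are at most $C|\im x|^{-C}$. By Lemma~\ref{lem:conc}, $\tr\bR=G_n+O_2(n^{-1})$. The choice $\Xi=\bR\bB$, with $\bB$ deterministic, shows that $\bL=(V_n'(M)-A-\tr\bR)\bR$ satisfies
\begin{equation}\label{eq:L}
 \Ex\bL=0,\qquad \Ex|\Tr\bB\bL|^2=O(\tr\bB\bB^*).
\end{equation}
The definition of $\bL$ can be rewritten as
\begin{equation}\label{eq:loop}
 (Z_n-A)\bR=\bD+\bL+(\tr\bR-G_n)\bR .
\end{equation}
In particular,
\begin{equation}\label{eq:entry}
 (Z_n-a_i)\Ex\bR_{ii}=D_i+O(n^{-1}),\qquad (Z_n-a_i)\bR_{ij}=\bD_{ij}+O_2(n^{-1/2}).
\end{equation}
Let $\Pi$ be the projection onto the first $k$ coordinates, and let $\bS(z)=(z-A)^{-1}(1-\Pi)$.

\begin{lem}\label{lem:mixed}
The moments $m_{j,l}=\tr M^jA^l$ converge in $L^2$ to those of a measure $\sigma_a(d\lambda)\alpha(da)$, which depends only on $(V,\alpha)$ and has first marginal $\mu$. For each compact subset of $\C\setminus\supp\alpha$ there is $\delta>0$ such that, whenever $Z_n(x)$ lies in this set,
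\begin{equation}\label{eq:curve}
 F_n(x,Z_n(x))=\frac1n\sum_{i\le k}\Ex\bR_{ii}+O(n^{-1-\delta}).
\end{equation}
\end{lem}

\begin{proof}
Let $j,l=O(\log n)$, so that the event $\|M\|>R$ is negligible. Taking $\Xi=M^jA^l$ in \eqref{eq:ibp} gives
\[
 m_{j,l+1}=\tr V_n'(M)M^jA^l-\sum_{p+p'=j-1}m_{p,0}m_{p',l}+O_2(C^{j+l}n^{-1}).
\]
This recursion determines the limits of all $m_{j,l}$ from $\mu$. For each $n$ the numbers $\Ex m_{j,l}$ are the moments of a positive measure on $\R^2$, so the first claim follows.

By Lemma~\ref{lem:conc}, $\sd(m_{j,0})\le C^{j+1}/n$. Also $|m_{j,l}|\le R^jL^l$ when $\|M\|\le R$. Induction on $l$ gives $\sd(m_{j,l})\le C_1^jC_2^{l+1}/n$, where $C_1$ is chosen large and then $C_2$ is chosen large. On a real neighborhood of $\supp\alpha$, the function $a\mapsto(z-a)^{-2}$ is within $Ce^{-cl}$ of a polynomial of degree $l$ with coefficients $O(e^{Cl})$, uniformly for $z$ in the compact set. Take $l$ to be a small multiple of $\log n$. We obtain $\sd(\tr\bS(z)^2\bD)=O(n^{-\delta})$ for some $\delta\in(0,1/2)$.

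Put $\bS=\bS(Z_n)$. Multiplying \eqref{eq:loop} by $\bS^2$ gives $\tr\bS\bR=\tr\bS^2\bD+O_2(n^{-1})$, so $\sd(\tr\bS\bR)=O(n^{-\delta})$. Multiplying \eqref{eq:loop} by $\bS$ and taking $\Ex\tr$ gives \eqref{eq:curve}, with the error $\Ex[(\tr\bR-G_n)\tr\bS\bR]$.
\end{proof}

For a compactly supported probability measure $\sigma$, set
\[
 g_\sigma(x)=\int\frac{d\sigma(\lambda)}{x-\lambda},\qquad
 D_\sigma(x)=\int\frac{V'(x)-V'(\lambda)}{x-\lambda}\,d\sigma(\lambda).
\]
We say that $\sigma$ is \emph{admissible for} $a\in\R$ if
\begin{equation}\label{eq:adm}
 (Z(x)-a)g_\sigma(x)=D_\sigma(x),\qquad x\notin\R .
\end{equation}
By \eqref{eq:entry}, $\sigma_a$ is admissible for $a$, for $\alpha$-almost every $a$. By Lemma~\ref{lem:mixed}, $F_n$ converges to
\begin{equation}\label{eq:F}
 F(x,z)=V'(x)-z-\int\frac{D_{\sigma_a}(x)}{z-a}\,d\alpha(a).
\end{equation}
Using \eqref{eq:adm} and $G=\int g_{\sigma_a}d\alpha(a)$, we find
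\begin{equation}\label{eq:FH}
 F(x,z)=(Z(x)-z)H(x,z),\qquad H(x,z)=1-\int\frac{g_{\sigma_a}(x)}{z-a}\,d\alpha(a).
\end{equation}
The equation $G=\int D_{\sigma_a}(V'-G-a)^{-1}d\alpha(a)$ cannot hold with $x$ bounded and $|G|$ large. Hence $G$ is bounded, and $\mu$ has a bounded density $\rho$. At almost every $\lambda$ with $\rho(\lambda)>0$ we have $\im Z(\lambda+i0)=\pi\rho(\lambda)$, whereas $\im g_\sigma\le0$ in the upper half-plane. Thus
\begin{equation}\label{eq:Dpos}
 D_\sigma\ge0\ \text{ on }\supp\mu\quad\text{for every admissible }\sigma .
\end{equation}

Now let $E$ be as in (a) or (b), or let $V$ be convex and let $E$ be any real point with $\im G(E+i\eta)\to0$ as $\eta\downarrow0$. We have
\[
 \im Z(E+i\eta)=\eta\Big(V''(E)+\int\frac{d\mu(\lambda)}{(\lambda-E)^2+\eta^2}+o(1)\Big).
\]
So in all cases, at $x=E+i\eta$ with $\eta$ small,
\begin{equation}\label{eq:imZ}
 \im Z\to0,\qquad \im Z\ge\tfrac12|\im G|\ge c\eta .
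\end{equation}
In cases (a) and (b) we also have $\im Z/\eta\to\infty$. Let $z_0\in\R$ be a limit point of $Z(E+i\eta)$.

\begin{lem}\label{lem:pos}
If $\sigma$ is admissible for $z_0$, then $D_\sigma(E)>0$.
\end{lem}

\begin{proof}
If $V$ is convex, then $D_\sigma(E)>0$ unless $\sigma=\delta_E$. This measure is not admissible, since $G$ is not a polynomial. In the other two cases $D_\sigma(E)\ge0$ by \eqref{eq:Dpos}. Suppose that $D_\sigma(E)=0$.

In case (a), \eqref{eq:Dpos} forces a double zero. Then $|g_\sigma(E+i\eta)|\le C\eta^2/\im Z=o(\eta)$. This is impossible, because $|\im g_\sigma(E+i\eta)|\ge c\eta$ for a probability measure.

In case (b), $\int(E-\lambda)^{-1}d\mu(\lambda)$ is finite since $G$ is bounded. Hence $Z(x)\to z_0$ as $x\downarrow E$. Also $Z'=V''-G'>0$ on $(E,\infty)$. So $g_\sigma=D_\sigma/(Z-z_0)$ is analytic on $(E,\infty)$, and $\sigma$ lives on $(-\infty,E]$. This gives $|g_\sigma(E+i\eta)|\ge c$, which contradicts $|g_\sigma(E+i\eta)|\le C\eta/\im Z\to0$.
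\end{proof}

Admissibility is preserved under weak limits of measures on $[-R,R]$. Lemma~\ref{lem:pos} therefore gives $D_{\sigma_a}(E)\ge c$ for $\alpha$-almost every $a$ in a small interval $J$ around $z_0$. Let $x=E+i\eta$ run along a sequence with $Z(x)\to z_0$. Since $\im D_{\sigma_a}(x)=O(\eta)$, \eqref{eq:imZ} shows that, after shrinking $J$,
\[
 -\im g_{\sigma_a}=\frac{\re D_{\sigma_a}\im Z-\im D_{\sigma_a}\re(Z-a)}{|Z-a|^2}\ge\frac{c\,|\im G|}{|Z-a|^2},\qquad a\in J.
\]
The integral of the left side over $J$ is at most $|\im G|$. By Fatou's lemma, $\int_J(z_0-a)^{-2}d\alpha(a)<\infty$. Hence $z_0\notin\supp\alpha$ by \eqref{eq:thick}.

The cluster set of $Z$ at $E$ from the upper half-plane is connected. Its points outside $\supp\alpha$ are zeros of $F(E,\cdot)$, and these are isolated. Therefore $Z(x)\to z_0$ and $F(E,z_0)=0$.

\begin{lem}\label{lem:spike}
We have $\partial_xF(E,z_0)>0$. If $a_1,\dots,a_k\to z_0$, then $\bD(E)_{ij}\to\partial_xF(E,z_0)\delta_{ij}$ in $L^1$ for $i,j\le k$.
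\end{lem}

\begin{proof}
Since $F$ does not depend on the spikes, we may assume for both claims that $k\ge1$ and $a_1,\dots,a_k\to z_0$. Let $i,j\le k$ and $\bS=\bS(a_i)$. Take $\Xi=[M,\bS\bR e_je_i^*]$ in \eqref{eq:ibp}. Using $M\bR=x\bR-1$, we compute
\[
 \Tr\Xi\,(V_n'(M)-A)=-\big(M(1-\Pi)\bR\big)_{ij},\qquad
 \operatorname{div}\Xi=\delta_{ij}\Tr\bS\bR-\bR_{ij}\Tr\bS .
\]
As $\Xi$ has rank at most two, it follows that
\[
 (x-\tr\bS)\bR_{ij}-(M\Pi\bR)_{ij}=(1-\tr\bS\bR)\delta_{ij}+O_2(n^{-1/2}).
\]
Pass to a subsequence along which the upper-left $k\times k$ block of the spectral measure of $M$ converges in law. By Lemma~\ref{lem:mixed}, the Cauchy transform $\mathbf g$ of the limit almost surely satisfies $(x-\mathbf X)\mathbf g(x)=H(x,z_0)\I_k$ for some Hermitian matrix $\mathbf X$.

In an eigenbasis of $\mathbf X$ the matrix $\mathbf g$ is diagonal. Each diagonal entry has the form $g_\sigma=H(x,z_0)/(x-x_*)$, where $x_*$ is an eigenvalue of $\mathbf X$ and $\sigma$ is a probability measure. By \eqref{eq:entry}, $\sigma$ is admissible for $z_0$. So \eqref{eq:FH} gives
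\[
 F(x,z_0)=(x-x_*)D_\sigma(x).
\]
Since $F(E,z_0)=0$ and $D_\sigma(E)>0$, we conclude that $x_*=E$ and $D_\sigma(E)=\partial_xF(E,z_0)$. This proves both claims, as Lemma~\ref{lem:conc} provides uniform integrability.
\end{proof}

By Lemma~\ref{lem:spike}, $X$ is well defined and real analytic, and $X(Z(x))=x$ near $E$. If $X'(z_0)\ne0$, then $Z$ is real on the real line near $E$, and $E\notin\supp\mu$. So at a zero of $\mu$ we have
\[
 0=\partial_zF(E,z_0)=-1+\int\frac{D_{\sigma_a}(E)}{(z_0-a)^2}\,d\alpha(a).
\]
Together with \eqref{eq:Dpos}, this implies
\[
 \partial_z^3F(E,z_0)=6\int\frac{D_{\sigma_a}(E)}{(z_0-a)^4}\,d\alpha(a)>0.
\]
Thus either $X''(z_0)\ne0$, or $X''(z_0)=0$ and $X'''(z_0)<0$. In both cases exactly one local inverse of $X$ maps the upper half-plane into itself. By \eqref{eq:imZ} this inverse is $Z$, and $\rho=\pi^{-1}\im Z$ has the stated behavior.

Finally, let $V$ be convex. If $Z$ has a nonreal limit point at a real point, then the cluster set argument shows that $Z$ has a limit there. All other real points were treated above. So $Z$ is continuous in the closed upper half-plane, and $\rho$ is continuous. The zeros of $\rho$ in $\supp\mu$ form a compact discrete set, which is finite. This proves Theorem~\ref{thm:shape}.

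\section{Proof of Theorem~\ref{thm:main}}

Set $t=n^{-\epsilon}$. We write $\tO(h)$ for $O(t^{-C}h)$, where the exponent $C$ does not depend on $\epsilon$, and similarly $\tO_2$. We take $\epsilon>0$ so small that each of the finitely many errors $\tO(n^{-c})$ below tends to zero. We then fix an integer $m\ge2$ with $t^m\le n^{-2}$. Implied constants may depend on $\epsilon$ and $m$. Let $W_s$ be Hermitian Brownian motion with $\Ex|(W_s)_{ij}|^2=s/n$.

\begin{lem}\label{lem:gauss}
There is a random Hermitian matrix $Y$ with $\|Y\|\le R+1$, independent of $W$, such that the laws of $M$ and $Y+W_t$ are at total variation distance $O(n^{-5})$.
\end{lem}

\begin{proof}
The generator of $W$ is $\frac1{2n}\Delta$. For $p_s=e^{-n^2S_s}$ we have
\begin{equation}\label{eq:heat}
 \Big(\partial_s+\frac{\Delta}{2n}\Big)p_s=-n^2p_s\Big[\partial_sS_s+\frac1{2n}\Delta S_s-\frac n2\|\nabla S_s\|_{HS}^2\Big].
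\end{equation}
Consider the algebra generated by $n^{-2}$ and the normalized traces of words in $M$ and $A$. It is preserved by $S\mapsto n^{-1}\Delta S$ and by $(S,S')\mapsto n\Tr\nabla S\,\nabla S'$, and these operations are given by formulas which do not otherwise depend on $n$. Start from $S_0=\tr(V_n(M)-AM)$, make the bracket in \eqref{eq:heat} vanish as a formal power series in $s$, and truncate at a fixed high order. This gives a real function $S_s$ with two properties, for $s\le t$ and $\|M\|\le R+2$: the bracket is $O(n^{-7})$, and $n\nabla S_s$ is bounded in operator norm.

Let $M_0$ have the law \eqref{eq:model}, and solve $dM_s=dW_s-n\nabla S_s(M_s)ds$ until $\|M_s\|$ reaches $R+2$. Since $t\to0$, the event
\[
 \mathcal E=\Big\{\sup_{s\le t}\|M_s\|<R+2,\ \|M_t\|\le R+1\Big\}
\]
has probability $1-O(e^{-cn})$. Let $\mathcal W$ be Wiener measure with Lebesgue initial distribution. By Girsanov's theorem, It\^o's formula and \eqref{eq:heat}, the law of the path on $\mathcal E$ has density
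\[
 c_np_0(M_0)\cdot\frac{p_t(M_t)}{p_0(M_0)}\,(1+O(n^{-5}))=c_np_t(M_t)(1+O(n^{-5}))
\]
with respect to $\mathcal W$. The measure $\mathcal W$ is invariant under time reversal. So, up to the factor $1+O(n^{-5})$, the reversed path is a Brownian motion started from the measure $c_np_t(Y)1_{\|Y\|\le R+1}dY$ and restricted to $\mathcal E$. For each starting point this restriction removes probability $O(e^{-cn})$. The initial measure therefore has mass $1+O(n^{-5})$, and its normalization is the required law of $Y$.
\end{proof}

We may thus replace $M$ by $Y+W_t$ in the theorem and in all estimates of resolvents. Define
\[
 \Omega(z)=X_n(z)-t\big(V_n'(X_n(z))-z\big),\qquad \omega=\Omega(z_n),\qquad \omega_i=\Omega(a_i)\quad(i\le k).
\]
Since $X_n'(z_n)=O(n^{-1/2})$, we have $\Omega'=t(1+O(t))$ for $|z-z_n|\le t^2$. So $\Omega$ has an analytic inverse on $|y-\omega|\le t^3/2$. On this disc we use the variables
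\begin{equation}\label{eq:vars}
 z=\Omega^{-1}(y),\qquad x=X_n(z),\qquad \Gamma(y)=V_n'(x)-z .
\end{equation}
Note that $y+t\Gamma(y)=x$.

\begin{lem}\label{lem:gap}
With probability tending to one, the eigenvalues $y_1,\dots,y_n$ of $Y$ can be labeled so that
\begin{gather}
 y_i=\omega_i+\tO(n^{-1/2})\quad(i\le k),\qquad |y_j-\omega|>t^4\quad(j>k),\label{eq:gap}\\
 \frac1n\sum_{j>k}\frac1{y-y_j}=\Gamma(y)+\tO(n^{-1})\qquad\text{for }|y-\omega|\le t^5.\label{eq:GY}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: the branch of the curve.} Let $\theta=\pi/4$ at an edge and $\theta=\pi/2$ at a cusp. Consider the sector
\[
 \Sigma=\{y:\ t^6\le|y-\omega|\le t^3/2,\ |\arg(y-\omega)-\theta|\le1/10\}.
\]
For $y\in\Sigma$, the expansion of $X_n$ at $z_n$ shows that $\im z>0$ and $\im x>t^{16}$. We claim that
\begin{equation}\label{eq:branch}
 \zeta:=Z_n(x)-z=\tO(n^{-1}),\qquad y\in\Sigma .
\end{equation}
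Near $(E,z_0)$, $F_n(x,z)$ is $x-X_n(z)$ times a function bounded away from zero. Take a small closed disc $B$ around $z_0$, and $r_1>0$ such that $|X_n-E|>2r_1$ on $\partial B$. Let $U=\{x:|x-E|<r_1,\ \im x>t^{16}\}$. If $x\in U$ and $Z_n(x)\in B$, then \eqref{eq:curve} gives
\[
 X_n(Z_n(x))=x+\tO(n^{-1}),
\]
and in particular $Z_n(x)\notin\partial B$. At $x=E+i\eta_0$, with $\eta_0$ small and fixed, $Z_n(x)$ tends to $Z(x)$, which lies in the upper half of $B$. By connectedness, $Z_n(U)\subset B$.

The critical values of $X_n$ in $B$ are within $O(n^{-3/4})$ of $E_n$. So $X_n$ has $q$ inverse branches on $U$, at mutual distance at least $t^C$, and exactly one of them takes values in the upper half-plane. At each point of $U$, $Z_n$ is within $\tO(n^{-1})$ of one branch. By connectedness this is always the same branch, and it is identified at $E+i\eta_0$. This proves \eqref{eq:branch}.

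\emph{Step 2: the resolvent of $Y$.} Let $y\in\Sigma$ and $y'=x-tG_n(x)=y+t\zeta$. Set $\bT=(y-Y)^{-1}$ and $\bT'=(y'-Y)^{-1}$, and note that $\im y'\ge\im x$. Conditionally on $Y$, Gaussian integration by parts shows that $\bL'=(W_t-t\tr\bR)\bR$ satisfies \eqref{eq:L}, with $\tO$ in place of $O$. We have the identity
\begin{equation}\label{eq:sub}
 \bR-\bT'=\bT'\bL'+t(\tr\bR-G_n)\bT'\bR .
\end{equation}
Since $G_n(x)=\Gamma(y)-\zeta$, we find from \eqref{eq:entry}, \eqref{eq:branch} and \eqref{eq:sub} that, for $i,j\le k$,
\begin{align}
 \tr\bT&=\Gamma(y)+\tO_2(n^{-1}),\label{eq:T1}\\
 \bT_{ij}&=\frac{\bD(x)_{ij}}{z-a_i}+\tO_2(n^{-1/2}),\label{eq:T2}\\
 \Ex\bT_{ii}&=\frac{D_i(x)}{z-a_i}+\tO(n^{-1}).\label{eq:T3}
\end{align}
We need $\Ex\tr\bT$ more precisely. On a slightly smaller sector, Cauchy's formula and \eqref{eq:T1} give $\tr\bT^2=-\Gamma'(y)+\tO_2(n^{-1})$. By \eqref{eq:sub}, the same formula holds for $\tr\bT'\bR$. Taking $\Ex\tr$ in \eqref{eq:sub} then yields $\Ex\tr\bT'=G_n(x)+\tO(n^{-2})$. Hence
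\[
 \Ex\tr\bT=\Gamma(y)-\zeta\,(1+t\Gamma'(y))+\tO(n^{-2}),\qquad 1+t\Gamma'(y)=\frac{X_n'(z)}{\Omega'(z)}.
\]
On the other hand, $F_n(x,z+\zeta)=-\zeta X_n'(z)\partial_xF_n(x,z)+\tO(n^{-2})$. Inserting \eqref{eq:curve} and \eqref{eq:entry}, we obtain
\begin{equation}\label{eq:T4}
 \Ex\Tr\bT=n\Gamma(y)+\sum_{i\le k}\frac{D_i(x)}{\partial_xF_n(x,z)\,\Omega'(z)\,(z-a_i)}+\tO(n^{-\delta}).
\end{equation}
The same argument gives \eqref{eq:T1}--\eqref{eq:T4} on the conjugate sector.

\emph{Step 3: counting eigenvalues.} Define
\[
 \chi(y)=\prod_{l=1}^m\frac{l^2t^8}{(y-\omega-lt^4e^{i\theta})(y-\omega-lt^4e^{-i\theta})}.
\]
This function is positive on $\R$ and at least $c$ on $[\omega-t^4,\omega+t^4]$. It is $1+o(1)$ for $|y-\omega|\le t^5$, and it is $O(t^{2m})$ on the circle $|y-\omega|=t^3/2$.

Let $\psi$ be $\chi$ or $(y-\omega_i)^2\chi$. By partial fractions, $\psi(Y)=-\sum_p(\operatorname{Res}_p\psi)(p-Y)^{-1}$, where all poles $p$ lie in the two sectors. The main terms $h(y)$ of \eqref{eq:T2}, \eqref{eq:T3} and \eqref{eq:T4} are meromorphic in the disc, with at most simple poles at the $\omega_i$. The integral of $\psi h$ over the circle is negligible, by the choice of $m$. By the residue theorem we may therefore replace $-\sum_p(\operatorname{Res}_p\psi)h(p)$ by the sum of the residues of $\psi h$ at the $\omega_i$. Using Lemma~\ref{lem:spike} and $\Omega'(a_i)\sim t$, we get
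\begin{gather}
 t^{-1}\chi(Y)_{ij}\to\partial_xF(E,z_0)\delta_{ij}\quad\text{in probability},\label{eq:c1}\\
 \Ex\big[(Y-\omega_i)^2\chi(Y)\big]_{ii}=\tO(n^{-1}),\qquad \Ex\Tr\chi(Y)\to k .\label{eq:c2}
\end{gather}

If $k\ge1$, let $\bQ$ consist of the first $k$ columns of $\chi(Y)^{1/2}$. With probability tending to one, its least singular value $s_{\min}$ is at least $c\sqrt t$ by \eqref{eq:c1}, and
\[
 \varrho:=\|Y\bQ-\bQ\diag(\omega_1,\dots,\omega_k)\|=\tO(n^{-1/2})
\]
by \eqref{eq:c2}. Kahan's residual bound \cite[Section 11.10]{Parlett} states that $Y$ has $k$ eigenvalues, with distinct indices, such that $|y_i-\omega_i|\le\sqrt2\,\varrho/s_{\min}$. These eigenvalues contribute $k+o(1)$ to $\Tr\chi(Y)$. By \eqref{eq:c2} and the positivity of $\chi$, the contribution of all other eigenvalues tends to zero in probability. This last statement also holds when $k=0$, and \eqref{eq:gap} follows.

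On the event \eqref{eq:gap}, the function $n^{-1}\sum_{j>k}(y-y_j)^{-1}-\Gamma(y)$ is analytic and $O(t^{-4})$ for $|y-\omega|\le t^4/2$. By \eqref{eq:T1}, with probability tending to one it is $\tO(n^{-1})$ at the $2m$ points $\omega+lt^5e^{\pm i\theta}$, $1\le l\le m$. For $|y-\omega|\le t^5$, its interpolating polynomial at these points is $\tO(n^{-1})$, and Hermite's remainder is $O(t^{2m-4})$. This proves \eqref{eq:GY}.
\end{proof}

Fix a sequence of matrices $Y$ with the properties in Lemma~\ref{lem:gap}. The eigenvalues of $Y+W_t$ form a determinantal process with kernel \cite{BH,J}
\[
 \frac{n}{(2\pi i)^2t}\int dy\oint dw\,
 e^{\frac n{2t}((y-x)^2-(w-x')^2)}\frac1{y-w}\prod_{j=1}^n\frac{y-y_j}{w-y_j}.
\]
Here $y$ runs upward along a vertical line, and the $w$-contour encircles the $y_j$ positively without meeting this line. Substitute $x=E_n+N\xi/n$, $x'=E_n+N\xi'/n$, $y=\omega+tu/N$ and $w=\omega+tv/N$, and write $y_j=\omega+tu_j/N$. After a conjugation, the rescaled kernel has the integrand of \eqref{eq:K}, with $b_i$ replaced by $u_i$ and with $\Phi$ replaced by
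\[
 \Phi_n(u)=\frac\kappa2u^2+\frac nN(\omega-E_n)u+\sum_{j>k}\log\Big(1-\frac u{u_j}\Big),\qquad\kappa=\frac{nt}{N^2}\ge1 .
\]
By \eqref{eq:gap}, $u_i\to b_i$ for $i\le k$. Set $\ell=n^{1/10}$. By \eqref{eq:GY}, \eqref{eq:vars} and \eqref{eq:param}, uniformly for $|u|\le3\ell$,
\begin{equation}\label{eq:phase}
 \Phi_n'(u)=\frac nN\big(X_n(\Omega^{-1}(y))-E_n\big)+\tO(N^{-1})=\Phi'(u)+o(1+|u|^q).
\end{equation}
Cut the rays in \eqref{eq:K} at length $\ell$. By \eqref{eq:phase} and dominated convergence, the integral over the cut rays tends to $\K(\xi,\xi')$, locally uniformly in $\xi,\xi'$. It remains to complete the contours by pieces of negligible contribution.

For real $p$ and $s$,
\[
 \partial_s\re\Phi_n(p+is)=s\Big(\sum_{j>k}|p+is-u_j|^{-2}-\kappa\Big).
\]
So there is a continuous function $s(p)\ge0$ such that $\re\Phi_n(p+is)$ increases for $0<s<s(p)$ and decreases for $s>s(p)$. It satisfies $s(u_j)>0$ for $j>k$, and $s(p)=0$ for $|p|\ge n^C$. The function $\Theta(p)=\re\Phi_n(p+is(p))$ is convex. Indeed, $\Theta'(p)=\Phi_n'(p+is(p))$ is continuous, and it is increasing by \cite{Biane}. By \eqref{eq:phase}, at a cusp we have $s(r+1)<\ell$. At an edge we have $\Phi_n''>0$, and hence $s(p)=0$, on $[r+1,2\ell]$. In both cases $\Theta(r+1)=O(1)$.

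Continue the $u$-contour vertically to infinity from the ends of its rays. On the added pieces $\re\Phi_n\le-c\ell^{q+1}$, and $e^{\Phi_n}$ has Gaussian decay for $|u|\ge n^C$.

From the ends of the $v$-rays, move vertically to the curves $p\pm is(p)$. Then follow these curves away from the origin until they have met beyond all the $u_j$. At an edge, enclose the poles $u_j>0$, $j>k$, by the part of these curves with $p\ge\ell$; note that $\Theta(\ell)\ge c\ell^3$. The vertical moves increase $\re\Phi_n$. By the convexity of $\Theta$, all added pieces satisfy
\[
 |\re v|\ge c\ell,\qquad\re\Phi_n(v)\ge c\ell^q|\re v| .
\]
Their length is at most $n^C$, since they consist of segments and of arcs of an algebraic curve of degree at most $2n$, inside a disc of polynomial radius. The $u$- and $v$-contours stay at distance at least $c$ from each other. So the added pieces contribute $O(n^Ce^{-c\ell^{q+1}})$.

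The conditional kernels therefore converge locally uniformly to $\K$, and so the conditional Laplace functionals converge. Averaging over $Y$ proves the first statement of the theorem.

\medskip

It remains to prove \eqref{eq:top} in case (b). We first extend the curve to the right of $E$. For $\alpha$-almost every $a$, the measure $\sigma_a$ lives on $\supp\mu$, so $g_{\sigma_a}(x)\ge c$ as $x\downarrow E$. If $a>z_0$, then \eqref{eq:adm} would give $D_{\sigma_a}(E)<0$, contrary to \eqref{eq:Dpos}. Hence $\supp\alpha\subset(-\infty,z_0)$. By \eqref{eq:FH}, the function $H(x,Z(x))=-\partial_zF(x,Z(x))$ is then strictly increasing for $x>E$, and it tends to $0$ at $E$. Therefore
\[
 \partial_xF(x,Z(x))=Z'(x)H(x,Z(x))>0,\qquad x>E .
\]
It follows that $X_n$ is defined and converges to $X$ near $[z_0,Z(R+2)]$, and that $X_n'(z)\ge c(z-z_n)$ on $[z_n,Z(R+2)]$.

Let $z_*$ be any point of the last interval, and put $\omega_*=\Omega(z_*)$. We have $t\le\Omega'(z_*)\le C$, so $\Omega$ is invertible on $|y-\omega_*|\le t^3/2$. On the sector $\Sigma-\omega+\omega_*$ we have $\im x\ge c|z-z_*|^2>t^{16}$. So Steps 1 and 2 apply uniformly in $z_*$; away from $z_0$ there is only one local branch in Step 1. Thus \eqref{eq:T4} holds on this sector.

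Apply the residue computation of Step 3 to $\psi(y)=t^{-8}(y-\omega)^2\chi(y-\omega_*+\omega)$. Use a circle around $\omega_*$ of radius between $t^3/4$ and $t^3/2$ which stays at distance $ct^3$ from $\omega$. Since $\psi(\omega_i)=\tO(n^{-2/3})$, we obtain $\Ex\Tr\psi(Y)=\tO(n^{-\delta})$. If $\omega_*\ge\omega+t^4$, then $\psi\ge c$ on $[\omega_*,\omega_*+t^4]$. A union bound over $O(t^{-4})$ intervals shows that, with probability tending to one, $Y$ has no eigenvalue above $\omega+t^4$.

On this event the right-hand part of the $v$-contour can be omitted, and then $\re(u-v)\ge1$ on the contours. So the rescaled one-point function is at most $Ce^{-\xi}$ for all $\xi\ge0$. Together with the convergence of the kernel, this gives \eqref{eq:top}. Theorem~\ref{thm:main} is proved.

\section{Proof of Theorem~\ref{thm:rate}}

We first show that $V''>0$ implies \eqref{eq:C}. Let $\bar a(\lambda)$ be the conditional mean of $a$ given $\lambda$ under $\sigma_a(d\lambda)\alpha(da)$. Integrate \eqref{eq:adm} against $\alpha$ and take imaginary parts on the real line. This gives $\bar a=V'-2\re G$, $\mu$-almost everywhere.

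At finite $n$, let $v_j$ be the eigenvector of $\lambda_j$. Then $\Ex[v_j^*Av_j\,|\,\lambda]=n^{-1}\partial_j\log I(\lambda)$. Since $\log I$ is convex and symmetric, these numbers are ordered as the $\lambda_j$ are. Hence
\[
 \Ex[\tr Af_1(M)\,\tr f_2(M)]\le\Ex[\tr f_1(M)\,\tr Af_2(M)]
\]
for bounded continuous $f_1,f_2\ge0$ with $\supp f_1$ to the left of $\supp f_2$. By Lemma~\ref{lem:mixed}, $\bar a$ is nondecreasing. The function $V'-2\re G$ is continuous on $\R$ by Section~\ref{sec:one}, and it increases on each component of $\R\setminus\supp\mu$. So it is nondecreasing on $\R$. This says that $\re Z-V'/2$ is nondecreasing, and \eqref{eq:C} follows.

Now assume \eqref{eq:C}. Then $(\re G)'\le\min(V''-2c,C)$ on $\R$ in the sense of distributions. Fix a large $R'$ and convolve with the Poisson kernel. We find that $\re Z'>0$ on
\[
 U=\{|\re x|<R',\ |\im x|<\eta_0\}\setminus[-R-1,R+1]
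\]
if $\eta_0$ is small. The upper half of $U$ is convex, so $Z$ is injective there. Since $\im Z$ increases in the vertical direction, $Z$ maps this half into the upper half-plane. By symmetry and monotonicity on the real line, $Z$ is injective on $U$. Choose ellipses $\cC'$ and $\cC$ in $U$ which surround the slit and are symmetric about $\R$, with $\cC'$ inside $\cC$. If they are long enough, then $Z(\cC')$ is a positively oriented Jordan curve which surrounds $[-L,L]$ and $z_0$ and lies inside $Z(\cC)$.

From now on, condition all expectations on $\|M\|\le R$. This changes $F_n$ by an exponentially small amount. A smooth cutoff in $\Xi$ shows that the first equation in \eqref{eq:entry} holds uniformly on $\cC\cup\cC'$. Let $w$ range over a compact subset of the interior of $Z(\cC)$ which is disjoint from $\supp\alpha$. As in \eqref{eq:FH}, for $x\in\cC\cup\cC'$,
\begin{equation}\label{eq:FHn}
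 F_n(x,w)=(Z_n(x)-w)H_n(x,w)+O(n^{-1}),\qquad H_n=1-\frac1n\sum_{i>k}\frac{\Ex\bR_{ii}}{w-a_i}.
\end{equation}

We use a Wiener--Hopf factorization, which is related to the approach of \cite{ZJ}. The function $Z_n-w$ has winding number one on $\cC$. Splitting $\log((Z_n(x)-w)/x)$ by Cauchy integrals gives $Z_n-w=e_+e_-$. Here $e_+$ is analytic and nonzero inside $\cC$, $e_-$ is analytic and nonzero outside, and both are bounded above and below on $\cC$. At infinity,
\[
 e_-(x)=x-\beta_n(w)+O(x^{-1}),\qquad \beta_n(w)=\frac1{2\pi i}\oint_{\cC}\frac{xZ_n'(x)\,dx}{Z_n(x)-w}.
\]
The function $\beta_n$ is analytic on compact subsets of the whole interior of $Z(\cC)$. Set $\Psi_n(w)=\beta_n(w)+\tr\bS(w)$. Then $e_-H_n$ is analytic outside $\cC$ and equals $x-\Psi_n(w)+O(x^{-1})$. Divide \eqref{eq:FHn} by $e_+$ and apply Cauchy's formula on $\cC$. For $x$ in compact sets inside $\cC$ we obtain
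\[
 F_n(x,w)=e_+(x)\big(x-\Psi_n(w)+O(n^{-1})\big).
\]
Take first $x=X_n(w)$, and then $x\in\cC'$ and $w=Z_n(x)$. This gives
\begin{equation}\label{eq:Psi}
 X_n=\Psi_n+O(n^{-1})\ \text{ near }z_0,\qquad \Psi_n(Z_n(x))=x+O(n^{-1})\ \text{ on }\cC'.
\end{equation}

The limiting objects of the pair $(V_n,\tilde\alpha_n)$, which we mark with a tilde, satisfy \eqref{eq:Psi} without errors. The convergence to $\mu$ holds for all sequences of potentials and sources tending to $(V,\alpha)$, so a diagonal argument gives $\tilde Z_n\to Z$. By assumption, $\Psi_n-\tilde\Psi_n=\beta_n-\tilde\beta_n+O(n^{-1})$. On $\cC'$ set
\[
 h_n=G_n-\tilde G_n,\qquad\psi_n=\tilde Z_n'\cdot(\beta_n-\tilde\beta_n)\circ\tilde Z_n .
\]
Subtract the two versions of the second equation in \eqref{eq:Psi}, and use $\Psi_n'\circ Z\to1/Z'$. The result is
\begin{equation}\label{eq:weld}
 \psi_n=(1+o(1))h_n+O(n^{-1})\qquad\text{on }\cC'.
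\end{equation}

Let $P$ be the Cauchy projection of $L^2(\cC')$ onto the functions analytic inside $\cC'$. Let $P_n$ be the Cauchy projection of the curve $\tilde Z_n(\cC')$, transported to $\cC'$ by $f\mapsto\tilde Z_n'\cdot f\circ\tilde Z_n$, and define $P_\infty$ in the same way using $Z$. Then $Ph_n=0$ and $P_n\psi_n=\psi_n$. The operator $P_n-P$ has the analytic kernel
\[
 \frac1{2\pi i}\bigg(\frac{\tilde Z_n'(x)}{\tilde Z_n(x')-\tilde Z_n(x)}-\frac1{x'-x}\bigg).
\]
It is therefore compact, and it converges in norm to $P_\infty-P$.

We claim that $\|\psi\|\le C\|P\psi\|$ whenever $P_n\psi=\psi$ and $n$ is large. Otherwise, the identity $\psi=(P_n-P)\psi+P\psi$ and compactness produce a function $\psi\ne0$, analytic near $\cC'$, with $P_\infty\psi=\psi$ and $P\psi=0$. The first condition gives $\oint\psi\,dx=0$, so $\psi$ has a primitive $f$ on $\cC'$. It also shows that $f\circ Z^{-1}$ extends analytically to the interior of $Z(\cC')$. By the second condition, $f$ extends analytically to the exterior of $\cC'$, including infinity. Green's formula gives
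\[
 \iint_{\operatorname{int}Z(\cC')}|(f\circ Z^{-1})'|^2=\frac1{2i}\oint_{\cC'}\bar f\,df=-\iint_{\operatorname{ext}\cC'}|f'|^2 .
\]
Hence $\psi=0$, a contradiction.

By the claim and \eqref{eq:weld},
\[
 \|\psi_n\|\le C\|P(\psi_n-h_n)\|\le o(1)\|\psi_n\|+O(n^{-1}).
\]
So $\|\psi_n\|=O(n^{-1})$. By Cauchy's formula, $\beta_n-\tilde\beta_n=O(n^{-1})$ near $z_0$, and \eqref{eq:Psi} gives $X_n-\tilde X_n=O(n^{-1})$.

If $V_n=V$ and $\tilde\alpha_n=\alpha$, it follows that $z_n-z_0$, $E_n-E$ and $X_n'(z_n)$ are all $O(n^{-1})$. These errors are negligible on the scales of Theorem~\ref{thm:main}, which proves the last statement of Theorem~\ref{thm:rate}.

\begin{thebibliography}{99}

\bibitem{ADMV} M. Adler, J. Del\'epine, P. van Moerbeke and P. Vanhaecke. A PDE for non-intersecting Brownian motions and applications. \emph{Adv. Math.} 226, 2011.

\bibitem{Baik} J. Baik. On the Christoffel--Darboux kernel for random Hermitian matrices with external source. \emph{Comput. Methods Funct. Theory} 9, 2009.

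\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33, 2005.

\bibitem{BW1} J. Baik and D. Wang. On the largest eigenvalue of a Hermitian random matrix model with spiked external source I. Rank one case. arXiv:1010.4604.

\bibitem{BW2} J. Baik and D. Wang. On the largest eigenvalue of a Hermitian random matrix model with spiked external source II. Higher rank cases. arXiv:1104.2915.

\bibitem{BG} G. Ben Arous and A. Guionnet. Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108, 1997.

\bibitem{BBLP} M. Bertola, R. Buckingham, S.-Y. Lee and V. Pierce. Spectra of random Hermitian matrices with a small-rank external source: the critical and near-critical regimes. arXiv:1011.4983.

\bibitem{Biane} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.

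\bibitem{BDK} P. Bleher, S. Delvaux and A. Kuijlaars. Random matrix model with external source and a constrained vector equilibrium problem. \emph{Comm. Pure Appl. Math.} 64, 2011.

\bibitem{BI} P. Bleher and A. Its. Double scaling limit in the random matrix model: the Riemann--Hilbert approach. \emph{Comm. Pure Appl. Math.} 56, 2003.

\bibitem{BK} P. Bleher and A. Kuijlaars. Random matrices with external source and multiple orthogonal polynomials. \emph{Int. Math. Res. Not.}, 2004.

\bibitem{BK3} P. Bleher and A. Kuijlaars. Large $n$ limit of Gaussian random matrices with external source, part III: double scaling limit. \emph{Comm. Math. Phys.} 270, 2007.

\bibitem{BH} E. Br\'ezin and S. Hikami. Universal singularity at the closure of a gap in a random matrix theory. \emph{Phys. Rev. E} 57, 1998.

\bibitem{CP} M. Capitaine and S. P\'ech\'e. Fluctuations at the edges of the spectrum of the full rank deformed GUE. \emph{Probab. Theory Related Fields} 165, 2016.

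\bibitem{CNV} T. Claeys, T. Neuschel and M. Venker. Critical behavior of non-intersecting Brownian motions. \emph{Comm. Math. Phys.} 378, 2020.

\bibitem{CW} T. Claeys and D. Wang. Universality for random matrices with equi-spaced external source: a case study of a biorthogonal ensemble. arXiv:2202.03827.

\bibitem{CH} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195, 2014.

\bibitem{DK} E. Daems and A. Kuijlaars. A Christoffel--Darboux formula for multiple orthogonal polynomials. \emph{J. Approx. Theory} 130, 2004.

\bibitem{DFK} M. Duits, B. Fahs and R. Kozhan. Global fluctuations for multiple orthogonal polynomial ensembles. arXiv:1912.04599.

\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder. Cusp universality for random matrices I: local law and the complex Hermitian case. arXiv:1809.03971.

\bibitem{EPRSY} L. Erd\H{o}s, S. P\'ech\'e, J. Ram\'irez, B. Schlein and H.-T. Yau. Bulk universality for Wigner matrices. \emph{Comm. Pure Appl. Math.} 63, 2010.

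\bibitem{EO} B. Eynard and N. Orantin. Invariants of algebraic curves and topological expansion. \emph{Commun. Number Theory Phys.} 1, 2007.

\bibitem{GZ} A. Guionnet and O. Zeitouni. Large deviations asymptotics for spherical integrals. \emph{J. Funct. Anal.} 188, 2002; addendum, 216, 2004.

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.

\bibitem{J} K. Johansson. Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices. \emph{Comm. Math. Phys.} 215, 2001.

\bibitem{MS} A. Mart\'inez-Finkelshtein and G. Silva. Spectral curves, variational problems and the Hermitian matrix model with external source. arXiv:1907.08108.

\bibitem{Parlett} B. Parlett. \emph{The Symmetric Eigenvalue Problem}. SIAM, 1998.

\bibitem{Peche} S. P\'ech\'e. The largest eigenvalue of small rank perturbations of Hermitian random matrices. \emph{Probab. Theory Related Fields} 134, 2006.

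\bibitem{TW} C. Tracy and H. Widom. The Pearcey process. \emph{Comm. Math. Phys.} 263, 2006.

\bibitem{WX} D. Wang and S.-X. Xu. Critical Hermitian matrix model with external source and Boussinesq hierarchy. arXiv:2512.20343.

\bibitem{ZJ} P. Zinn-Justin. Universality of correlation functions of Hermitian random matrices in an external field. \emph{Comm. Math. Phys.} 194, 1998.

\end{thebibliography}

\end{document}
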